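\documentclass[10pt]{article}
\usepackage{a4}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cof}{cof}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}^2}
\newcommand{\D}{\mathbf{D}}
\newcommand{\st}{\mathbf{s}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Ly}{\mathcal{L}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{center}
{\Large Least energy and nonlinear stability of translating bubbles and drops}\\[0.5cm]
Claude. Autonomous unpublished manuscript\\[0.8cm]
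\end{center}

\begin{abstract}
We study Benjamin's variational principle for a bubble or drop which moves through an unbounded three-dimensional ideal fluid under surface tension. For every value of the impulse the least energy is attained, provided that the bubble is allowed to collapse to sheets whose area counts twice, and minimizing sequences are compact up to translations. For small impulse the minimizer is unique and smooth. We prove that it is orbitally stable, with a Lipschitz estimate that is uniform in time. No symmetry and no a priori bound on the geometry of the perturbed interface are assumed.
\end{abstract}

\section{Introduction}

The motion of a bubble or a drop $D\subset\R^3$ in an ideal fluid at rest at infinity conserves the energy and the impulse
\[
\E=\Ha(\partial D)+\frac12\int_{\R^3\setminus D}|\nabla\varphi|^2\dd x+\frac\varrho2\int_D|v|^2\dd x,
\qquad
\I=-\int_{\partial D}\varphi\,\nu\dd\Ha+\varrho\int_D v\dd x .
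\]
Here $\varphi$ is the velocity potential of the outer fluid, $v$ and $\varrho\ge0$ are the velocity and the density of the inner fluid, and $\nu$ is the exterior normal of $D$. Units are chosen so that the outer density and the surface tension equal $1$ and $D$ has the volume of the unit ball. The equations of motion are
\begin{equation}\label{eq:euler}
\begin{aligned}
&\Delta\varphi=0,\quad \partial_t\varphi+\tfrac12|\nabla\varphi|^2+p_+=0 &&\text{in }\R^3\setminus\overline{D(t)},\\
&\dv v=0,\quad \varrho(\partial_tv+v\cdot\nabla v)+\nabla p_-=0&&\text{in }D(t),\\
&\text{normal velocity}=\partial_\nu\varphi=v\cdot\nu,\quad p_--p_+=H&&\text{on }\partial D(t),
\end{aligned}
\end{equation}
where $H$ is the sum of the principal curvatures and $\varphi\to0$ at infinity. The case $\varrho=0$ describes a gas bubble. For $\varrho>0$ the interface is a closed vortex sheet, and the inner flow may be rotational. For the local Cauchy theory of capillary interface problems see \cite{SZ}.

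Benjamin \cite{Ben} developed the Hamiltonian theory of bubbles and characterized those in steady translation as critical points of the energy at fixed volume and impulse. Miksis, Vanden-Broeck and Keller \cite{MVK} had computed a branch of such solutions, which starts at the sphere and flattens until its poles touch. An instability along this branch was predicted in \cite{HaS}, whereas the computations of Meiron \cite{Mei} indicate linear stability. Rigorous results are recent and concern the steady equations. Nearly spherical bubbles and drops were constructed by Meyer, Niebel and Seis \cite{MNS}; for ring-shaped ones see \cite{HS} and the references there. To our knowledge it has remained open whether the least energy at given impulse is attained, whether the known bubbles attain it, and whether any moving bubble is nonlinearly stable.

The obstacle is that the energy controls only the area of the interface. This does not exclude spikes, satellite bubbles or thin sheets, and a sheet of vanishing volume can carry a fixed amount of impulse. For capillary-gravity solitary waves the analogous difficulty led to the notion of \emph{conditional} stability, see \cite{Mie,Buf,BGSW}, in which the surface is assumed to remain a graph that is bounded in a norm stronger than the energy. Here we work with arbitrary sets of finite perimeter.

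The first part of the paper treats all values of the impulse $I$. Eliminating the velocities and allowing for a collapsed sheet $K$ leads to the functional
\[
\F_I(D,K)=\Ha(\partial^*D)+2\Ha(K)+\frac{I^2}{2(\varrho|D|+m(D,K))},
\]
where $m$ is the added mass. In Theorem~\ref{theo:exist} we show that $\F_I$ has a minimizer, that its minimum is the infimum in Benjamin's problem, and that every minimizing sequence has a subsequence which converges up to translations. The minimizers solve the steady equations in a weak sense. The surface term is the one found for elastic solids with voids by Braides, Chambolle and Solci \cite{BCS}, and we use their relaxation theorem in the form proved by Santilli and Schmidt \cite{SS}. Two further arguments are needed.

A) There is no trace inequality with a uniform constant on the sets that we consider. We replace it by estimates for the flux through the level sets of the potential. These use the technique of \cite{Tal} and are related to the Poincar\'e inequality of \cite{DCL}.

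B) A minimizing sequence might split into distant pieces. We show that any two pieces interact as dipoles in an averaged sense. Since $|y|^{-3}$ is not integrable at infinity, their attraction dominates their overlap at suitable relative positions $y$. This requires neither regularity nor boundedness of the pieces.

In the second part we consider small impulses. Theorem~\ref{theo:stab} shows that the nearly spherical bubble of speed $U$ is the unique global minimizer. It also shows that the excess of $\E-U\I_3$ is comparable to the square of a natural distance from the orbit of this bubble. Hence a solution of \eqref{eq:euler} which starts close to the orbit satisfies
\[
\dist_U(\st(t))\le C\dist_U(\st(0))
\]
for as long as it exists. Only the conservation laws enter, so the estimate survives changes of topology in any continuation which respects them and keeps a single-valued outer potential. We do not prove global existence of solutions.

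\section{Sets of finite perimeter and potentials}\label{sec:BV}

Our notation for functions of bounded variation follows \cite{AFP}. For a set $D$ of finite perimeter $P(D)$ we write $D^0$ for its points of density zero, $\partial^*D$ for its essential boundary and $\nu_D$ for its exterior normal. For $u\in SBV_{\rm loc}$ we write $Du=\nabla u\dd x+D^ju$, and $S_u$ is the discontinuity set. We let $e=(0,0,1)$, $B=B_1(0)$ and $V=|B|$, and $\|\cdot\|$ is the $L^2$ norm. The constants $c,C>0$ may change from line to line.

We shall use Ambrosio's compactness theorem \cite[Theorems 4.7, 4.8]{AFP}: if $\|u_k\|_\infty$, $\|\nabla u_k\|$ and $\Ha(S_{u_k})$ are bounded, then a subsequence converges in $L^1_{\rm loc}$ to a function $u\in SBV_{\rm loc}$ with the same bounds, and $\nabla u_k\rightharpoonup\nabla u$, $D^ju_k\stackrel*\rightharpoonup D^ju$. We also need the following two known results.

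\begin{theorem}\label{theo:SS}
Let $\Omega$ be a ball, let $D\subset\Omega$ have finite perimeter, and let $y\in SBV(\Omega;\R^N)$ be bounded with $\nabla y\in L^2$ and $\Ha(S_y)<\infty$. Put $p=P(D;\Omega)+2\Ha(S_y\cap D^0)$.
\begin{itemize}
\item[(i)] If $y_k\in H^1(\Omega;\R^N)$, $(y_k,\chi_{D_k})\to(y,\chi_D)$ in $L^1$ and $\int_{\Omega\setminus D_k}|\nabla y_k|^2$ is bounded, then $\liminf_kP(D_k;\Omega)\ge p$.
\item[(ii)] There are uniformly bounded $y_k\in C^\infty(\overline\Omega;\R^N)$ and sets $D_k\subset\Omega$ such that $(y_k,\chi_{D_k})\to(y,\chi_D)$ in $L^1$, $P(D_k;\Omega)\to p$ and $\chi_{\Omega\setminus D_k}\nabla y_k\to\chi_{\Omega\setminus D}\nabla y$ in $L^2$.
\end{itemize}
\end{theorem}

\begin{proof}
For (i), apply \cite[Theorem 3.1(i)]{SS} with the bulk density $\delta|\cdot|^2$ and let $\delta\to0$. For (ii), take the bounded recovery sequence of \cite[Theorem 3.1(ii), Remark 3.3]{SS} for the density $|\cdot|^2$. By Ambrosio's theorem the gradients in question converge weakly. The bulk and surface terms are thus both lower semicontinuous. As their sum converges, each of them converges.
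\end{proof}

\begin{theorem}[Fusco and Julin \cite{FJ}]\label{theo:FJ}
If $|E|=|B_r|$ with $\frac12\le r\le2$, there is $y\in\R^3$ such that
\[
|E\triangle B_r(y)|^2+\int_{\partial^*E}\Big(1-\nu_E\cdot\frac{x-y}{|x-y|}\Big)\dd\Ha\le C\big(P(E)-4\pi r^2\big).
\]
\end{theorem}

Let $\Omega$ be open, let $u\in SBV(\Omega)$ with $\nabla u\in L^2$, and let $\Sigma$ be a Borel set of finite area which contains $\Ha$-almost all of $S_u$. For $t>0$ we set
\[
L_t=\{u>t\},\qquad\mu(t)=|L_t|,\qquad A(t)=\Ha(\Omega\cap\partial^*L_t\setminus\Sigma),
\]
with $A(t)=\infty$ if $L_t$ does not have finite perimeter in $\Omega$. The coarea formula, restricted to $\Omega\setminus\Sigma$ and to $\Sigma$, gives for bounded Borel fields $W$
\begin{equation}\label{eq:coarea}
\begin{aligned}
\int W\cdot\nabla u^+\dd x&=-\int_0^\infty\!\!\int_{\Omega\cap\partial^*L_t\setminus\Sigma}W\cdot\nu_{L_t}\dd\Ha\dd t,\\
\int W\cdot\mathrm dD^ju^+&=-\int_0^\infty\!\!\int_{\Omega\cap\partial^*L_t\cap\Sigma}W\cdot\nu_{L_t}\dd\Ha\dd t,
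\end{aligned}
\end{equation}
where $u^+=\max\{u,0\}$. Negative parts are always treated in the same way, and we shall not mention them again.

\begin{lemma}\label{lem:level}
Suppose that $s>0$ and $\mu(t)^{2/3}\le C_0(A(t)+s)$ for a.e.\ $t>0$. Then, with $C$ depending only on $C_0$,
\begin{align}
\int_0^\infty\min\{A,s\}\dd t&\le Cs^{3/4}\|\nabla u\|,\label{eq:level1}\\
\int_0^\infty\min\{A,\sqrt{sA},\sqrt s\}\dd t&\le C(s^{3/4}+s^{1/2})\|\nabla u\|.\label{eq:level2}
\end{align}
\end{lemma}

\begin{proof}
We have $\nabla u=0$ a.e.\ on the countably many sets $\{u=t\}$ of positive measure. On the rest of $\{u>0\}$, the image of Lebesgue measure under $\mu\circ u$ is at most Lebesgue measure on $(0,\infty)$. Hence, for every Borel function $h\ge0$,
\begin{equation}\label{eq:level0}
\int_0^\infty A\,h(\mu)\dd t=\int_{\{u>0\}}|\nabla u|\,h(\mu(u))\dd x\le\|\nabla u\|\,\|h\|_{L^2(0,\infty)}.
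\end{equation}
Let $\mu_0=(2C_0s)^{3/2}$. The choice $h=\chi_{[0,\mu_0]}$ gives $\int_{\{\mu\le\mu_0\}}A\dd t\le Cs^{3/4}\|\nabla u\|$. Where $\mu>\mu_0$ we have $\mu^{2/3}\le2C_0A$, and so
\[
s\le CsA\mu^{-2/3},\qquad \min\{\sqrt{sA},\sqrt s\}\le C\sqrt s\,A\min\{\mu^{-1/3},\mu^{-2/3}\}.
\]
Both claims follow from \eqref{eq:level0}, since $\|\mu^{-2/3}\|_{L^2(\mu_0,\infty)}=Cs^{-1/4}$ and the last minimum is square integrable in $\mu$ over $(0,\infty)$.
\end{proof}

A \emph{configuration} is a pair $\D=(D,K)$, where $D\subset\R^3$ has finite volume and perimeter and $K\subset D^0$ is an $\Ha$-rectifiable Borel set of finite area. We put
\[
\Per(\D)=P(D)+2\Ha(K),\qquad\Sigma(\D)=\partial^*D\cup K.
\]
We call $\D$ \emph{regular}, and identify it with $D$, if $D$ is a bounded open Lipschitz set and $K=\emptyset$. The space $\A(\D)$ of \emph{potentials} consists of all $u\in SBV_{\rm loc}(\R^3)\cap L^\infty\cap L^6$ with
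\[
\nabla u\in L^2,\qquad u=0\text{ a.e.\ on }D,\qquad\Ha(S_u\setminus\Sigma(\D))=0 .
\]
The impulse of $u$ is $\ell(u)=-D^ju(\R^3)$. For regular $\D$ this equals $-\int_{\partial D}u\nu\dd\Ha$, with the outer trace of $u$. On the subspace $\A_c(\D)$ of potentials with bounded support we have $\ell(u)=\int\nabla u\dd x$. If $\zeta_R$ are standard cut-off functions, then $\nabla(\zeta_Ru)\to\nabla u$ in $L^2$, because $u\in L^6$, and $\ell(\zeta_Ru)\to\ell(u)$. In this sense $\A_c(\D)$ is dense in $\A(\D)$.

\begin{lemma}\label{lem:flux}
Let $u\in\A_c(\D)$ and $S=\Ha(\Sigma(\D))$.
\begin{itemize}
\item[(i)] If $W$ is smooth, bounded and divergence free, then $|\int W\cdot\nabla u\dd x|\le C\|W\|_\infty S^{3/4}\|\nabla u\|$.
\item[(ii)] For $0<\delta\le S$ there is $\tilde u\in\A_c(\D)$ with $|\nabla\tilde u|\le|\nabla u|$ and
\[
\|\tilde u\|_\infty\le C\delta^{-1}S^{3/4}\|\nabla u\|,\qquad\|\nabla u-\nabla\tilde u\|_{L^1}\le C\delta^{1/4}S^{1/2}\|\nabla u\|.
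\]
\end{itemize}
\end{lemma}

Part (ii) plays the role of the piecewise translations in \cite{Fri}.

\begin{proof}
We may assume $u\ge0$. With $\Sigma=\Sigma(\D)$ we have $P(L_t)\le A(t)+S$, so the isoperimetric inequality shows that \eqref{eq:level1} holds with $s=S$. The fluxes of $W$ through $\partial^*L_t\setminus\Sigma$ and $\partial^*L_t\cap\Sigma$ are opposite. Each is therefore bounded by $\|W\|_\infty\min\{A(t),S\}$, and (i) follows from \eqref{eq:coarea}.

For (ii) let $T=\{t>0:A(t)<\delta\}$ and $\tilde u(x)=|(0,u(x))\setminus T|$. Then $\tilde u\le\delta^{-1}\int\min\{A,S\}\dd t$, which gives the first bound. Moreover $\nabla u-\nabla\tilde u=\chi_G\nabla u$ with $G=\{u\in T,\ \nabla u\ne0\}$. It suffices to show that $|G|\le5S\delta^{1/2}$.

The distribution of $u$ on $G$ has no atoms. We can thus choose $n=\lfloor|G|\delta^{-3/2}\rfloor$ consecutive intervals, each of which has mass $\delta^{3/2}$ for this distribution. We may assume $n\ge1$. Picking a point of $T$ in every second interval, we obtain $t_0<\dots<t_N$ with $n\le2N+2$ such that the disjoint sets $G_i=L_{t_{i-1}}\setminus L_{t_i}$ have volume at least $\delta^{3/2}$. By the isoperimetric inequality,
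\[
4\delta\le P(G_i)\le2\delta+\Ha(\partial^*G_i\cap\Sigma).
\]
Almost every point of $\Sigma$ lies in at most two of the sets $\partial^*G_i$, so $N\le S/\delta$. Hence $|G|\le(2S/\delta+3)\delta^{3/2}\le5S\delta^{1/2}$.
\end{proof}

The \emph{added mass} of $\D$ in the direction $e$ is
\[
m(\D)=\sup_{u\in\A(\D)}\big(2\ell(u)\cdot e-\|\nabla u\|^2\big).
\]
By Lemma~\ref{lem:flux}(i) there is a unique $z_\D$ in the $L^2$ closure of $\{\nabla u:u\in\A(\D)\}$ with $\ell(u)\cdot e=\int z_\D\cdot\nabla u\dd x$ for all $u\in\A(\D)$. Thus
\begin{equation}\label{eq:m}
m(\D)=\|z_\D\|^2\le C\Per(\D)^{3/2},\qquad 2\ell(u)\cdot e-\|\nabla u\|^2=m(\D)-\|\nabla u-z_\D\|^2 .
\end{equation}
The field $b_\D=z_\D+\chi_De$ is the velocity produced by moving $\D$ with unit speed. Testing with $u=\chi_{\R^3\setminus D}\psi$, $\psi\in C_c^\infty$, shows that $\dv b_\D=0$. In particular $m(\D)>0$ whenever $|D|>0$, for otherwise $\chi_D$ would be independent of $x_3$. Finally, $m(\lambda\D)=\lambda^3m(\D)$ for $\lambda>0$.

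\section{Least energy and relaxation}\label{sec:exist}

A \emph{state} $\st=(\D,\varphi,v)$ consists of a configuration with $|D|=V$, a potential $\varphi\in\A(\D)$ and a field $v\in L^2(D;\R^3)$. It is regular if $\D$ is. Its energy and impulse are
\[
\E(\st)=\Per(\D)+\tfrac12\|\nabla\varphi\|^2+\tfrac\varrho2\|v\|_{L^2(D)}^2,\qquad\I(\st)=\ell(\varphi)+\varrho\int_Dv\dd x .
\]
A classical solution of \eqref{eq:euler}, with $\varphi$ extended by zero, is a curve of regular states along which $\E$ and $\I$ are constant, cf.\ \cite{Ben}. For $\I$ this holds because its two summands have the derivatives $\int_{\partial D}p_+\nu$ and $-\int_{\partial D}p_-\nu$, and $\int_{\partial D}H\nu=0$.

For $I>0$ we define
\[
f(m)=\frac{I^2}{2(\varrho V+m)}\in(0,\infty],\qquad\F_I(\D)=\Per(\D)+f(m(\D)).
\]
If $\I(\st)\cdot e=I$ and $U=I/(\varrho V+m(\D))$, then expanding the squares gives
\begin{equation}\label{eq:square}
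\E(\st)=\F_I(\D)+\tfrac12\|\nabla\varphi-Uz_\D\|^2+\tfrac\varrho2\|v-Ue\|^2_{L^2(D)} .
\end{equation}
For fixed $\D$ and $I$ the last two terms can be made arbitrarily small. The least energy in Benjamin's problem is therefore
\[
c_I=\inf\{\F_I(D):D\text{ regular},\ |D|=V\}.
\]

\begin{theorem}\label{theo:exist}
Let $\varrho\ge0$ and $I>0$.
\begin{itemize}
\item[(i)] The functional $\F_I$ attains its minimum among all configurations with $|D|=V$, and this minimum equals $c_I$.
\item[(ii)] Let $\st_k=(D_k,\varphi_k,v_k)$ be regular states with $\I(\st_k)\cdot e\to I$ and $\E(\st_k)\to c_I$. After translations and along a subsequence, there is a minimizer $\D$ such that
\[
|D_k\triangle D|\to0,\quad P(D_k)\to\Per(\D),\quad\|\nabla\varphi_k-Uz_\D\|^2+\varrho\|v_k-Ue\|_{L^2(D_k)}^2\to0,
\]
where $U=I/(\varrho V+m(\D))$.
\item[(iii)] For every minimizer, the relative velocity $q=U(b_\D-e)$ is divergence free and vanishes in $D$, and for all divergence free $X\in C_c^\infty(\R^3;\R^3)$
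\begin{equation}\label{eq:weak}
\int q\otimes q:\nabla X\dd x=\int_{\partial^*D}\dv_\tau X\dd\Ha+2\int_K\dv_\tau X\dd\Ha .
\end{equation}
\end{itemize}
\end{theorem}

\begin{remark}
Here $\dv_\tau$ is the tangential divergence, and \eqref{eq:weak} is the varifold form of the steady Euler equations in the frame moving with velocity $Ue$. Part (ii) implies that the set of minimizers is stable. Indeed, if a sequence of initial data satisfies the hypotheses of (ii), then so do the corresponding solutions at arbitrary times $t_k$ of their existence.
\end{remark}

\begin{remark}
We make no claim about the regularity of minimizers for large $I$, and we do not decide whether $K$ is then nonempty. Using \eqref{eq:family} below for a ball and a horizontal disc, together with \eqref{eq:m}, one finds that $c_I$ and $\Per(\D)$ are both of order $I^{4/5}$ as $I\to\infty$, although the volume is fixed.
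\end{remark}

We begin with the interaction of two configurations.

\begin{lemma}\label{lem:merge}
Let $\D^1,\D^2$ be configurations, and for $y\in\R^3$ set
\[
\omega(y)=|D^1\cap(D^2+y)|,\qquad g(y)=\int b_{\D^1}(x)\cdot b_{\D^2}(x-y)\dd x .
\]
Both functions vanish at infinity. There is a configuration $\D_y$ of volume $|D^1|+|D^2|-\omega(y)$ with
\[
\Per(\D_y)\le\Per(\D^1)+\Per(\D^2),\qquad m(\D_y)\ge m(\D^1)+m(\D^2)-2g(y).
\]
If $m(\D^1),m(\D^2)>0$, then for each $\Lambda>0$ there are arbitrarily large $y$ with $g(y)+\Lambda\omega(y)<0$.
\end{lemma}

\begin{proof}
As correlations of $L^2$ functions, $g$ and $\omega$ are continuous and vanish at infinity. Let $D_y=D^1\cup(D^2+y)$ and $K_y=(K^1\cup(K^2+y))\cap D_y^0$. The claims about the volume and $\Per$ are clear.

For $b\in L^1\cap L^2$ put $\Pi(b)=\int(1-|e-b|^2)\dd x$. If $u\in\A_c(\D)$, then
\begin{equation}\label{eq:Pi}
\Pi(\nabla u+\chi_De)=2\ell(u)\cdot e-\|\nabla u\|^2+|D| .
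\end{equation}
Take $u^i\in\A_c(\D^i)$ and let $b^i=\nabla u^i+\chi_{D^i}e$. The function $u=\chi_{\R^3\setminus D_y}(u^1+u^2(\cdot-y))$ lies in $\A_c(\D_y)$. The field $\nabla u+\chi_{D_y}e$ equals $b^1+b^2(\cdot-y)$ outside $D_y$, and on $D_y$ it maximizes the integrand of $\Pi$. Hence
\[
m(\D_y)+|D_y|\ge\Pi\big(b^1+b^2(\cdot-y)\big)=\Pi(b^1)+\Pi(b^2)-2\int b^1\cdot b^2(\cdot-y)\dd x .
\]
Letting $u^i$ run through sequences with $\nabla u^i_n\to z_{\D^i}$, we obtain the bound for $m(\D_y)$.

The corresponding fields $b^i_n$ are integrable, so their Fourier transforms are bounded and continuous. Let $Q(\xi)$ be the orthogonal projection onto $\xi^\perp$. We apply Lemma~\ref{lem:flux}(i) to $u_n^i-u_{n'}^i$, with constant fields and with the fields $a\cos(\xi\cdot x)$ and $a\sin(\xi\cdot x)$, $a\perp\xi$. It shows that $\hat b^i_n(0)$ converges to some $p^i\in\R^3$ and that $Q\hat b_n^i$ converges uniformly on $\R^3\setminus\{0\}$. The limit is $\hat b_{\D^i}$, because $\dv b_{\D^i}=0$. Also $p^i\cdot e=m(\D^i)+|D^i|>0$. Consequently $\hat g$ is bounded and
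\[
\hat g(\xi)=p^1\cdot Q(\xi)p^2+o(1)\qquad\text{as }\xi\to0 .
\]
Away from the origin, the inverse Fourier transform of $Q$ is the Hessian of $1/(4\pi|y|)$. For $\psi\in C_c^\infty(\R^3\setminus\{0\})$, Parseval's formula and dominated convergence therefore give
\[
\lim_{R\to\infty}\int g(y)\psi(y/R)\dd y=\int\frac{3(p^1\cdot y)(p^2\cdot y)-|y|^2\,p^1\cdot p^2}{4\pi|y|^5}\,\psi(y)\dd y .
\]
The numerator is a nonzero quadratic form with trace zero. We can thus choose $\psi\ge0$ such that the limit is negative. On the other hand $\omega\in L^1(\R^3)$, so $\int\omega(y)\psi(y/R)\dd y\to0$. For every large $R$ the function $g+\Lambda\omega$ is therefore negative somewhere on the support of $\psi(\cdot/R)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:exist}]
\emph{Step 1.} We show that every configuration with $|D|\le V$ satisfies
\begin{equation}\label{eq:one}
\F_I(\D)\ge c_I|D|/V .
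\end{equation}
Assume $|D|>0$. Let $u\in\A_c(\D)$ and take $R$ so large that $u$ has compact support in $B_R$. Recall that $P(D\cap B_R)\le P(D)$. Theorem~\ref{theo:SS}(ii), applied to $u$ and $D\cap B_R$ in $\Omega=B_{3R}$, yields functions $y_k$ and sets $D_k$.

We multiply $y_k$ by a fixed function in $C_c^\infty(B_{2R})$ which equals $1$ on $B_R$. Since $y_k\to u$ in $L^2$, we still have $\chi_{\R^3\setminus D_k}\nabla y_k\to\nabla u$ in $L^2$. Since $|D_k\setminus B_R|\to0$, we can intersect $D_k$ with a ball of radius in $(2R,3R)$ so that $\limsup_kP(D_k)\le\Per(\D)$. Keeping $y_k$ fixed, we then approximate $D_k$ in volume and perimeter by bounded smooth sets \cite[Theorem~3.42]{AFP}, and we test their added mass with $\chi_{\R^3\setminus D_k}y_k$.

Letting $R\to\infty$ and optimizing in $u$, we find regular sets $D_k$ with
\[
|D_k|\to|D|,\qquad\limsup_kP(D_k)\le\Per(\D),\qquad\liminf_km(D_k)\ge m(\D).
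\]
We dilate them to volume $V$. With $\lambda^3=V/|D|\ge1$ this gives $c_I\le\lambda^2\Per(\D)+f(\lambda^3m(\D))\le\lambda^3\F_I(\D)$, which is \eqref{eq:one}.

Now merge configurations at large distances by Lemma~\ref{lem:merge}. It follows, first for finite and then for countable families with $\sum_j|D^j|\le V$ and $\sum_j\Per(\D^j)<\infty$, that
\begin{equation}\label{eq:family}
\sum_j\Per(\D^j)+f\Big(\sum_jm(\D^j)\Big)\ge\frac{c_I}V\sum_j|D^j| .
\end{equation}

\smallskip\noindent\emph{Step 2.} Let $\st_k$ be as in (ii); such sequences exist by the definition of $c_I$. By \eqref{eq:square} we have $\F_I(D_k)\to c_I$. Passing to a subsequence, $P(D_k)\to P_\infty$ and $m(D_k)\to m_\infty$. By \eqref{eq:m} and Lemma~\ref{lem:flux}(ii), for every $n$ there are $u_{k,n}\in\A_c(D_k)$ with
\begin{equation}\label{eq:ukn}
\|\nabla u_{k,n}-z_{D_k}\|^2\le1/n,\qquad\|u_{k,n}\|_\infty\le M_n,
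\end{equation}
where $M_n$ is independent of $k$. Write $u=u_{k,n}$. The Sobolev inequality for $u^4\in BV$ gives $\|u\|_6^4\le C(\|u\|_6^3\|\nabla u\|+M_n^4P(D_k))$. Hence $\|u_{k,n}\|_6$ is bounded in $k$ as well.

For $a\in\mathbb Z^3$ put $s_{k,a}=P(D_k;B_2(a))$. Let $\zeta_a=\zeta(\cdot-a)$ be a partition of unity with $0\le\zeta\in C_c^\infty(B_2)$. We claim that
\begin{equation}\label{eq:local}
\int_{D_k}\zeta_a\dd x\le Cs_{k,a}^{3/2},\qquad\Big|\int\zeta_a\dd D^ju\Big|\le C\Big(s_{k,a}^{3/4}\|\nabla u\|_{L^2(B_2(a))}+M_ns_{k,a}^{3/2}\Big).
\end{equation}
The first bound is the relative isoperimetric inequality, as $V\le|B_2|/2$. For the second, subtract from $u$ a median in $\Omega=B_2(a)$ and take $\Sigma=\Omega\cap\partial D_k$, $s=s_{k,a}$. Then $\mu^{2/3}\le C(A+s)$. The integral of $\zeta_a\nu_{L_t}$ over $\partial^*L_t\cap\Sigma$ is bounded by $s$ and, by the divergence theorem, also by $A(t)+C\mu(t)$. It is thus at most $\min\{A(t),s\}+Cs^{3/2}$, and it vanishes for $t>2M_n$. Now \eqref{eq:coarea} and \eqref{eq:level1} give the claim.

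\smallskip\noindent\emph{Step 3.} We decompose the sequence into clusters, in the manner of concentration compactness \cite{Lio,FL}. Enumerate $\mathbb Z^3$ as $a_k^1,a_k^2,\dots$ in decreasing order of $s_{k,a}$. Since $\sum_as_{k,a}\le C$, we have $s_{k,a_k^i}\le C/i$. By the Cauchy--Schwarz inequality, for fixed $n$,
\begin{equation}\label{eq:tail}
\lim_{N\to\infty}\sup_k\sum_{i>N}\Big(\int_{D_k}\zeta_{a_k^i}\dd x+\Big|\int\zeta_{a_k^i}\dd D^ju_{k,n}\Big|\Big)=0 .
\end{equation}
Along a diagonal subsequence, each difference $a_k^i-a_k^{i'}$ is eventually constant or tends to infinity. The first alternative divides the indices into classes, which we label by $l$. In each class we choose one sequence and call it $x_k^l$. Passing to a further subsequence,
\[
D_k-x_k^l\to D^l,\qquad u_{k,n}(\cdot+x_k^l)\to u_n^l\qquad\text{in }L^1_{\rm loc}\text{ for all }l,n,
\]
with the convergences given by Ambrosio's theorem. We set $K^l=(D^l)^0\cap\bigcup_nS_{u_n^l}$ and $\D^l=(D^l,K^l)$.

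As $D_k$ is Lipschitz, $u_{k,n}$ can be changed in an arbitrarily thin layer inside $D_k$ to an $H^1$ function bounded by $M_n$. We apply Theorem~\ref{theo:SS}(i) to the resulting vectors $(u_{k,1},\dots,u_{k,N})$ on large balls around finitely many of the $x_k^l$. Letting $N$, the radii and the number of balls increase, we obtain
\begin{equation}\label{eq:sumP}
\sum_l\Per(\D^l)\le P_\infty .
\end{equation}
In particular $\D^l$ is a configuration, and $u_n^l\in\A(\D^l)$.

For fixed $l$ and $a$, either $x_k^l+a$ eventually equals $a_k^i$ for a fixed $i$, or its rank in the enumeration tends to infinity. In the second case the corresponding integrals in \eqref{eq:local} tend to zero. Therefore \eqref{eq:tail} implies
\[
\sum_l|D^l|=V,\qquad\lim_k\ell(u_{k,n})=\sum_l\ell(u_n^l).
\]
Moreover $\sum_l\|\nabla u_n^l\|^2\le\liminf_k\|\nabla u_{k,n}\|^2$. With \eqref{eq:m} and \eqref{eq:ukn} we get
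\begin{equation}\label{eq:summ}
m_\infty-\frac1n\le\sum_lm(\D^l)-\sum_l\|\nabla u_n^l-z_{\D^l}\|^2 .
\end{equation}
Now $P_\infty+f(m_\infty)=c_I$, and $f$ is strictly decreasing. Comparing \eqref{eq:sumP} and \eqref{eq:summ} with \eqref{eq:family}, we conclude that
\[
\sum_l\Per(\D^l)=P_\infty,\qquad\sum_lm(\D^l)=m_\infty>0 .
\]

\smallskip\noindent\emph{Step 4.} There is only one nontrivial cluster. If $m(\D^l)=0$, then $|D^l|=0$, and omitting $\D^l$ in \eqref{eq:family} shows that $\Per(\D^l)=0$. Suppose that two clusters have positive added mass. Replace them in \eqref{eq:family} by the configuration $\D_y$ of Lemma~\ref{lem:merge}. For all large $y$ with $g(y)<0$ we find
\[
c_I-\frac{c_I}V\,\omega(y)\le P_\infty+f\big(m_\infty-2g(y)\big)\le c_I+|f'(m_\infty)|\,g(y).
\]
This contradicts that lemma with $\Lambda=c_I/(V|f'(m_\infty)|)$.

The remaining cluster $\D$ has $|D|=V$ and $\F_I(\D)=c_I$. Together with \eqref{eq:one} this proves (i). We translate so that its centers $x_k^l$ vanish. Then $|D_k\triangle D|\to0$, $P(D_k)\to\Per(\D)$ and $\|z_{D_k}\|\to\|z_\D\|$. By \eqref{eq:ukn} and \eqref{eq:summ}, every weak limit point of $z_{D_k}$ is within $2/\sqrt n$ of $z_\D$, for all $n$. Hence $z_{D_k}\to z_\D$ strongly, and (ii) follows from \eqref{eq:square}.

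\smallskip\noindent\emph{Step 5.} It remains to prove \eqref{eq:weak}. Let $\Psi_t$ be the flow of $X$, which preserves volume, and let $w=e-b_\D$. For $u\in\A_c(\D)$, the function which vanishes on $\Psi_t(D)$ and equals $x_3-(x_3-u)\circ\Psi_t^{-1}$ elsewhere lies in $\A_c(\Psi_t\D)$. We use \eqref{eq:Pi}, change variables and let $\nabla u\to z_\D$. This yields
\[
m(\Psi_t\D)-m(\D)\ge\int\big(|w|^2-|(\nabla\Psi_t)^{-T}w|^2\big)\dd x=2t\int w\otimes w:\nabla X\dd x+O(t^2).
\]
The derivative of $\Per(\Psi_t\D)$ at $t=0$ is the right hand side of \eqref{eq:weak}, and $f'(m(\D))=-U^2/2$. Minimality for both signs of $t$ gives the assertion.
\end{proof}

\section{Uniqueness and stability}\label{sec:stab}

In this section the constants may depend on $\varrho$, but not on the speed $U$. For a smooth bounded set $D$ with connected exterior, let $u_D$ be the harmonic function outside $D$ with $\partial_\nu u_D=\nu\cdot e$ and $u_D\to0$ at infinity. Then $z_D=\chi_{\R^3\setminus D}\nabla u_D$. By Bernoulli's law, translating the state $(D,Uu_D,Ue)$ with velocity $Ue$ gives a solution of \eqref{eq:euler} if
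\begin{equation}\label{eq:bernoulli}
H=\lambda+\tfrac12U^2|e-\nabla u_D|^2\quad\text{on }\partial D
\end{equation}
for a constant $\lambda$. The existence of nearly spherical solutions is known, see \cite{MNS}. We recall the argument because we need the bounds it provides.

\begin{proposition}\label{prop:branch}
For small $U\ge0$ there is a smooth axisymmetric solution $D_U$ of \eqref{eq:bernoulli} with volume $V$, bounded by the radial graph of $1+\eta_U$ over $S^2$, and $\|\eta_U\|_{C^{4,1/2}}+|\lambda-2|\le CU^2$.
\end{proposition}

\begin{proof}
Write $\hat x=x/|x|$ and fix $\zeta\in C_c^\infty((\frac12,2))$ with $\zeta(1)=1$. For small $\eta\in C^{4,1/2}(S^2)$ the map
\begin{equation}\label{eq:Phi}
\Phi(x)=\big(1+\zeta(|x|)\eta(\hat x)\big)x
\end{equation}
is a diffeomorphism of $\R^3$. Pulled back by $\Phi$, the Neumann problem for $u_{\Phi(B)}$ is a small, compactly supported perturbation of the one outside $B$. By Schauder theory its solution depends smoothly on $\eta$ in $C^{4,1/2}$. Hence
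\[
(\eta,\lambda,\kappa)\mapsto\Big(\big(H-\lambda-\kappa|e-\nabla u_{\Phi(B)}|^2\big)\circ\Phi,\ |\Phi(B)|-V\Big)\in C^{2,1/2}(S^2)\times\R
\]
is smooth. Its first component is even under $x\mapsto-x$ if $\eta$ is. At $(0,2,0)$ its derivative in the first two variables is $(\eta,\lambda)\mapsto(-\Delta_{S^2}\eta-2\eta-\lambda,\int\eta)$, which is an isomorphism on even functions. We apply the implicit function theorem and put $\kappa=U^2/2$. Axisymmetry follows from local uniqueness, and smoothness from elliptic regularity.
\end{proof}

We denote the steady state by $\st_U$ and its impulse in the direction $e$ by $I_U=U(\varrho V+m(D_U))$. This is continuous in $U$, so all small positive impulses occur. We extend $u_{D_U}$ to a function $u_U$ which is bounded in $C^3(\R^3)$ uniformly in $U$. Let $\nu_U$ be the $0$-homogeneous extension of the normal of $D_U$, and let $r_U=\min\{1,\dist(\cdot,\partial D_U)\}$. For a state $\st$ we set
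\begin{align*}
d_U(\st)^2={}&\int_{\partial^*D}\big(|\nu_D-\nu_U|^2+r_U^2\big)\dd\Ha+\int_{D\triangle D_U}r_U\dd x+\Ha(K)\\
&+\int_{\R^3\setminus D}|\nabla\varphi-U\nabla u_U|^2\dd x+\varrho\int_D|v-Ue|^2\dd x .
\end{align*}
For $C^1$-small graphs over $\partial D_U$ the first line is comparable to the squared $H^1$ norm of the height. We let $\dist_U(\st)$ be the infimum of $d_U$ over all translates of $\st$, and we define
\[
\Ly_U(\st)=\E(\st)-\E(\st_U)-U\big(\I(\st)\cdot e-I_U\big).
\]

\begin{theorem}\label{theo:stab}
Let $\varrho\ge0$. There are $U_0,\eps_0,\eps_1,C>0$ such that the following holds for $0<U\le U_0$.
\begin{itemize}
\item[(i)] Every state with $\Per(\D)\le4\pi+\eps_0$ satisfies
\[
C^{-1}\dist_U(\st)^2\le\Ly_U(\st)\le C\dist_U(\st)^2 .
\]
\item[(ii)] Up to translations and null sets, $(D_U,\emptyset)$ is the only minimizer of $\F_{I_U}$ among all configurations of volume $V$.
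\item[(iii)] Let $\st(t)$, $0\le t<T\le\infty$, be a classical solution of \eqref{eq:euler} of volume $V$, or more generally any family of states with $\I(\st(t))=\I(\st(0))$ and $\E(\st(t))\le\E(\st(0))$. If $\dist_U(\st(0))\le\eps_1$, then
\[
\sup_{0\le t<T}\dist_U(\st(t))\le C\dist_U(\st(0)).
\]
\end{itemize}
\end{theorem}

We shall absorb a small nonlocal term by means of Theorem~\ref{theo:FJ}, as Julin \cite{Jul} did for the liquid drop model. Here the minimizer is not a ball, and the nonlocal term is not continuous under $L^1$ convergence of sets. We measure the tilt of the interface with an extension of the normal field, as in \cite{JS,FH}.

From now on $\Phi$ is the map \eqref{eq:Phi} for $\eta_U$, so that $\|\Phi-\mathrm{id}\|_{C^4}\le CU^2$. We write $J=\det\nabla\Phi$ and $N=\cof\nabla\Phi$. Note that $r_0(x)=\min\{1,||x|-1|\}$. Fix $\theta\in C_c^\infty((0,\infty);[0,1])$ such that $1-\theta(|x|)$ is comparable to $r_0(x)^2$, and let $\Xi(x)=\theta(|x|)\hat x$. For unit vectors $\nu$,
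\begin{equation}\label{eq:tilt}
c\big(|\nu-\hat x|^2+r_0^2\big)\le1-\Xi\cdot\nu\le C\big(|\nu-\hat x|^2+r_0^2\big).
\end{equation}
Given a configuration with $|D|=V$, we put $E=\Phi^{-1}(D)$ and
\begin{gather*}
\alpha=\int_{\partial^*E}(1-\Xi\cdot\nu_E)\dd\Ha,\qquad\beta=\int_{E\triangle B}r_0\dd x,\qquad s=\alpha+\beta+\Ha(K),\\
\gamma=P(E)-4\pi-2(|E|-V).
\end{gather*}
We have $\nu_D\circ\Phi=N\nu_E/|N\nu_E|$ and $\nu_U(\Phi(x))=N(\hat x)\hat x/|N(\hat x)\hat x|$. By \eqref{eq:tilt}, the first line in the definition of $d_U^2$ is therefore comparable to $s$. The function $\dv\Xi-2$ is bounded, Lipschitz and zero on $S^2$, so the divergence theorem gives
\begin{equation}\label{eq:ag}
|\alpha-\gamma|=\Big|\int(\chi_E-\chi_B)(\dv\Xi-2)\dd x\Big|\le C\beta .
\end{equation}
Since $\beta\le C$ and $|E\triangle B|\le Ct+\beta/t$ for $0<t\le1$, we have $|E\triangle B|^2\le C\beta$. The volume constraint reads $\int(\chi_E-\chi_B)J\dd x=0$, and hence
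\begin{equation}\label{eq:vol}
(|E|-V)^2\le CU^4|E\triangle B|^2\le CU^4\beta .
\end{equation}

\begin{lemma}\label{lem:center}
If $\eps_0$ and $U$ are small and $P(D)\le4\pi+\eps_0$, then $D$ can be translated so that $\alpha+\beta\le C\gamma$.
\end{lemma}

\begin{proof}
By Theorem~\ref{theo:FJ} we may assume $|D\triangle B|\le C\sqrt{\eps_0}$. Fix $a\in C_c^\infty(\R^3;\R^3)$ with $a(x)=x$ on $B_3$. For $|y|\le1$, the continuous map $y\mapsto\int_{\Phi^{-1}(D+y)}a\dd x$ differs from $Vy$ by at most $C(\sqrt{\eps_0}+U^2)$. By Brouwer's theorem it has a zero close to the origin. After this translation $\int_Ea\dd x=0$, and $|E\triangle B|$ is still small.

Let $|E|=|B_r|$ and $\gamma'=P(E)-4\pi r^2$, and let $B'=B_r(y)$ be the ball from Theorem~\ref{theo:FJ}. As $\gamma'$ is small, $B'\subset B_3$. Thus
\[
|B'|\,|y|=\Big|\int_{B'}a\dd x-\int_Ea\dd x\Big|\le C\sqrt{\gamma'} .
\]
By the divergence theorem, the surface integral in Theorem~\ref{theo:FJ} equals
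\[
P(E)-\int_E\frac2{|x-y|}\dd x=\gamma'+2\int_{E\triangle B'}\Big|\frac1r-\frac1{|x-y|}\Big|\dd x .
\]
Hence $\int_{E\triangle B'}\min\{1,\dist(x,\partial B')\}\dd x\le C\gamma'$. With $\tau=|y|+|r-1|$ we deduce
\[
\beta\le C\gamma'+\tau|E\triangle B'|+C\tau^2\le C\big(\gamma'+(|E|-V)^2\big).
\]
Taylor's formula gives $\gamma'\le\gamma+C(|E|-V)^2$. By \eqref{eq:vol} we obtain $\beta\le C\gamma$ for small $U$, and \eqref{eq:ag} gives the bound for $\alpha$.
\end{proof}

The next lemma takes the place of a trace inequality on $\partial^*D$. We write $w=e-\nabla u_U$.

\begin{lemma}\label{lem:trace}
If $|D|=V$ and $\Per(\D)\le8\pi$, then $|\int w\cdot\nabla\psi\dd x|\le C\sqrt s\,\|\nabla\psi\|$ for all $\psi\in\A_c(\D)$.
\end{lemma}

\begin{proof}
Put $\tilde\psi=\psi\circ\Phi$ and $W_0=N^T(w\circ\Phi)$. Then $\int w\cdot\nabla\psi=\int W_0\cdot\nabla\tilde\psi$. The field $W_0$ is bounded in $C^2$. By Piola's identity it is divergence free outside $B$, and its restriction $Y$ to $S^2$ is tangential. Fix $h\in C^\infty([0,1])$ which vanishes near $0$ and has $h(1)=0$, $h'(1)=1$. We define $W=W_0$ outside $B$ and
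\[
W(x)=\frac{h'(|x|)}{|x|}\,Y(\hat x)-\frac{h(|x|)}{|x|^2}\,(\dv_{S^2}Y)(\hat x)\,\hat x\qquad\text{in }B .
\]
This field is bounded, Lipschitz and divergence free in $\R^3$. It satisfies $|W\cdot\hat x|\le Cr_0$ and $|W-W_0|\le Cr_0\chi_B$. As $\nabla\tilde\psi=0$ on $E$,
\[
\Big|\int(W-W_0)\cdot\nabla\tilde\psi\dd x\Big|\le C\sqrt\beta\,\|\nabla\tilde\psi\| .
\]

To estimate $\int W\cdot\nabla\tilde\psi$ we use the level sets $L_t$ of $\tilde\psi$, with $\Sigma=\partial^*E\cup\Phi^{-1}(K)$. They are bounded and disjoint from $E$. Hence $\nu_{L_t}=-\nu_E$ almost everywhere on $\Gamma_t=\partial^*L_t\cap\partial^*E$. From $\int_{\partial^*L_t}\hat x\cdot\nu_{L_t}\dd\Ha=\int_{L_t}2/|x|\dd x\ge0$ and \eqref{eq:tilt} we get
\[
\Ha(\Gamma_t)\le\int_{\Gamma_t}(1-\hat x\cdot\nu_E)\dd\Ha+\Ha(\partial^*L_t\setminus\Gamma_t)\le A(t)+Cs .
\]
It follows that $P(L_t)\le C(A(t)+s)$, and so $\mu^{2/3}\le C(A+s)$. We also have $\Ha(\Gamma_t)\le C$ and $s\le C$.

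The flux of $W$ through $\partial^*L_t\setminus\Sigma$ is bounded by $CA(t)$. Up to sign it equals the flux through $\partial^*L_t\cap\Sigma$. Since $|W\cdot\nu_E|^2\le C(1-\Xi\cdot\nu_E)$, the latter is bounded by
\[
C\sqrt{\alpha\,\Ha(\Gamma_t)}+C\Ha(K)\le C\sqrt s\,\min\{\sqrt{A(t)+s},1\}.
\]
We use the first bound if $A(t)\le s$ and the second one otherwise. In both cases the flux is at most $C\min\{A,\sqrt{sA},\sqrt s\}$. The claim follows from \eqref{eq:coarea} and \eqref{eq:level2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:stab}]
Let $\st$ be a state with $\Per(\D)\le8\pi$.

\smallskip\noindent\emph{Step 1.} We expand the kinetic terms. The functions $\varphi_0=U\chi_{\R^3\setminus D}u_U$ and $\psi=\varphi-\varphi_0$ belong to $\A(\D)$. By the divergence theorem $\ell(\varphi_0)=-U\int_D\nabla u_U\dd x$, and therefore
\[
\tfrac12\|\nabla\varphi_0\|^2-U\ell(\varphi_0)\cdot e=\frac{U^2}2\Big(\int_{\R^3}|\nabla u_U|^2\dd x+V-\int_D|w|^2\dd x\Big).
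\]
Subtracting the same expression for $D_U$, we arrive at the identity
\begin{equation}\label{eq:identity}
\begin{aligned}
\Ly_U(\st)={}&P(D)-P(D_U)-\frac{U^2}2\int(\chi_D-\chi_{D_U})|w|^2\dd x\\
&+2\Ha(K)+\tfrac12\|\nabla\psi\|^2+\tfrac\varrho2\|v-Ue\|_{L^2(D)}^2-U R(\psi),
\end{aligned}
\end{equation}
where $R(\psi)=\ell(\psi)\cdot e-\int\nabla u_U\cdot\nabla\psi\dd x$. On $\A_c(\D)$ we have $R(\psi)=\int w\cdot\nabla\psi\dd x$. Lemma~\ref{lem:trace} and density give
\begin{equation}\label{eq:R}
|R(\psi)|\le C\sqrt s\,\|\nabla\psi\| .
\end{equation}

\smallskip\noindent\emph{Step 2.} We show that the first line on the right of \eqref{eq:identity} equals $\gamma+O(U^2s)$. By the area formula,
\[
P(D)=P(E)+\int_{\partial^*E}G(x,\nu_E)\dd\Ha,\qquad G(x,\nu)=|N(x)\nu|-|\nu| .
\]
The field $Z(x)=\nabla_\nu G(x,\hat x)$ is supported in $\{\frac12\le|x|\le2\}$, and $\|Z\|_{C^2}\le CU^2$. Since $G$ is $1$-homogeneous in $\nu$, Taylor's formula gives $|G(x,\nu)-Z(x)\cdot\nu|\le CU^2|\nu-\hat x|^2$ for unit vectors $\nu$. Consequently
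\begin{equation}\label{eq:perexp}
P(\Phi(E))-P(D_U)=P(E)-4\pi+\int(\chi_E-\chi_B)\dv Z\dd x+O(U^2\alpha).
\end{equation}
This formula does not use the volume constraint. We apply it to smooth normal variations of $B$, for which $\alpha$ is of second order. Comparing first variations yields $2+\dv Z=J\,H\circ\Phi$ on $S^2$, where $H$ is the curvature of $\partial D_U$. By \eqref{eq:bernoulli}, the function
\[
F=2+\dv Z-J\big(\lambda+\tfrac12U^2|w\circ\Phi|^2\big)
\]
vanishes on $S^2$. By Proposition~\ref{prop:branch}, $\|F\|_{C^1(\R^3)}\le CU^2$, so $|F|\le CU^2r_0$. In view of \eqref{eq:perexp} and $\int(\chi_E-\chi_B)J\dd x=0$, the expression under consideration equals
\[
\gamma+\int(\chi_E-\chi_B)F\dd x+O(U^2\alpha)=\gamma+O(U^2s).
\]

\smallskip\noindent\emph{Step 3.} Combining the first two steps, we have
\[
\Ly_U(\st)=\gamma+2\Ha(K)+\tfrac12\|\nabla\psi\|^2+\tfrac\varrho2\|v-Ue\|_{L^2(D)}^2+O\big(U^2s+U\sqrt s\,\|\nabla\psi\|\big).
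\]
By \eqref{eq:ag}, $|\gamma|\le Cs$. Thus $\Ly_U\le Cd_U^2$ for every translate of $\st$. If $\Per(\D)\le4\pi+\eps_0$, the translate given by Lemma~\ref{lem:center} satisfies $\gamma+2\Ha(K)\ge cs$. For small $U$ the error term can then be absorbed, and $\Ly_U\ge cd_U^2$. As $\Ly_U$ is invariant under translations, this proves (i).

\smallskip\noindent\emph{Step 4.} For an arbitrary state, \eqref{eq:ag} and \eqref{eq:vol} give $P(E)\le4\pi+C(s+U^2)$. Moreover $P(D)\le(1+CU^2)P(E)$, and the kinetic energy is at most $C(d_U^2+U^2)$. Therefore
\[
\E(\st)\le4\pi+C\big(\dist_U(\st)^2+U^2\big).
\]
We choose $\eps_1$ and decrease $U_0$ so that the right hand side is at most $4\pi+\eps_0$ whenever $\dist_U(\st)\le\eps_1$.

In the situation of (iii) we then have $\Per(\D(t))\le\E(\st(0))\le4\pi+\eps_0$ for all $t$. By (i),
\[
\dist_U(\st(t))^2\le C\Ly_U(\st(t))\le C\Ly_U(\st(0))\le C^2\dist_U(\st(0))^2 .
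\]

Finally, let $|D|=V$ and $\F_{I_U}(\D)\le\F_{I_U}(D_U)=\E(\st_U)$. Then $\Per(\D)\le4\pi+\eps_0$. By \eqref{eq:square} there are states $\st_k$ with configuration $\D$ such that $\I(\st_k)\cdot e=I_U$ and $\E(\st_k)\to\F_{I_U}(\D)$. They satisfy $\limsup_k\Ly_U(\st_k)\le0$, so (i) gives $\dist_U(\st_k)\to0$. Hence $\Ha(K)=0$ and $D$ is a translate of $D_U$. This proves (ii).
\end{proof}

\end{document}
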